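\documentclass[journal,onecolumn]{IEEEtran}
\usepackage{amsmath,amssymb,cite}

\newtheorem{definition}{\bf Definition}
\newtheorem{theorem}{\bf Theorem}
\newtheorem{lemma}{\bf Lemma}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\poi}{\operatorname{poi}}
\newcommand{\Pt}{\mathsf{P}}
\newcommand{\done}{\hfill$\square$}

\begin{document}
\title{Pattern Maximum Likelihood on Countably Infinite Alphabets: Root-$n$ Consistency and Minimax Optimality at Every Accuracy}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The pattern maximum likelihood (PML) estimator selects the list of symbol probabilities under which the observed multiplicities, stripped of their labels, are most likely. Its general guarantees stop near accuracy $n^{-1/4}$ in the work of Anevski, Gill and Zohren, and near $n^{-1/3}$ in that of Han and Shiragur, although sorting the empirical frequencies already achieves $n^{-1/2}$. This work closes that gap. We show that for every sample of size $n$, on any alphabet, the PML estimator is within Euclidean distance $n^{-1/2}$ of the sorted frequencies. It is therefore root-$n$ consistent uniformly over all discrete distributions, and we prove that it is asymptotically normal when the probabilities are distinct. We then determine the minimax sorted $\ell_1$ risk on $k$ symbols. Its order is $\min\{1,\sqrt{k/(n\log(2+k^3/n))}\}$ for all $n$ and $k$, and the PML estimator attains it without knowing $k$. Finally, we show that the same estimator attains the minimax rate $(n\log n)^{-(1-1/\alpha)}$ on power-law envelope families of every exponent $1<\alpha<2$.
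\end{abstract}

\begin{IEEEkeywords}
Pattern maximum likelihood, profiles, countably infinite alphabets, sorted distributions, minimax risk, envelope families.
\end{IEEEkeywords}

\section{Introduction}
Estimating a distribution whose symbols are unknown or irrelevant is a classical problem in statistics and information theory \cite{good,osz,vv}. The target is the decreasing list of the symbol probabilities, and the relevant data form the \emph{profile}, that is, the decreasing list of the observed multiplicities. Following their work on the compression of patterns \cite{osz}, Orlitsky \emph{et al.} \cite{osvz} proposed to maximize the probability of the observed profile. The resulting pattern (or profile) maximum likelihood estimator has no tuning parameter and can assign mass to symbols that have not been seen.

The accuracy of this estimator has proved hard to determine, because the likelihood is a non-concave sum over all matchings between observed and true symbols. Anevski, Gill and Zohren \cite{agz} proved consistency on countably infinite alphabets and, under tail conditions, rates approaching $n^{-1/4}$. They contrasted this with the rate $n^{-1/2}$ of the \emph{naive estimator}, which just sorts the empirical frequencies \cite{jw}. Acharya \emph{et al.} \cite{ados} and Hao and Orlitsky \cite{ho} showed that the PML estimator is sample-optimal for several tasks at moderate accuracy. Han and Shiragur \cite{hs} extended its optimality, in particular for the sorted $\ell_1$ loss, to accuracies above $n^{-1/3+\delta}$ for every $\delta>0$. All these analyses multiply the error probability of a reference estimator by a measure of the complexity of the set of profiles. This factor can be reduced for particular distributions \cite{ho2}, but Han \cite{han} showed that the exponent $1/3$ is a true limit of the general argument. This left open whether the PML estimator is root-$n$ consistent, and whether it remains optimal for the sorted distribution at high accuracy.

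We answer both questions affirmatively. The approach is to examine the posterior distribution of the hidden matching under the PML estimate itself. Maximality forces the posterior count of every symbol to be at least as concentrated as a Poisson variable. This holds for each individual profile, so no union bound is involved.

\subsection{Contributions}
Theorem~\ref{th_root} shows that the PML and naive estimators never differ by more than $n^{-1/2}$ in $\ell_2$, with the best possible constant. This gives root-$n$ consistency with no condition on the distribution. Theorem~\ref{th_clt} shows that when the probabilities are distinct, the PML estimator has the same Gaussian limit as the empirical frequencies of an observer who knows the true ranking of the symbols.

Next, Theorem~\ref{th_gain} quantifies the advantage of the PML estimator over the naive one. The symbols are split at a threshold. The heavy ones are estimated at the empirical rate, and the light ones with a logarithmic gain in sample size. For the light symbols we use a competitive argument in the spirit of \cite{ados,hs}, based on a two-stage description of the profile.

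Finally, Theorem~\ref{th_k} gives the minimax sorted $\ell_1$ risk on $k$ symbols up to absolute constants for all $n$ and $k$, and shows that the PML estimator attains it. This removes the accuracy restriction of \cite{hs}. It also determines the risk around $k=n^{1/3}$, where Han, Jiao and Weissman \cite{hjw} left a sub-polynomial gap. Theorem~\ref{th_power} is the corresponding result for power-law envelope families.

\subsection{Organization of the Paper}
Section~\ref{sec_pre} describes the model. Sections~\ref{sec_root}, \ref{sec_gain} and \ref{sec_minimax} state the results on root-$n$ consistency, logarithmic gains and minimax optimality, and Section~\ref{sec_sum} summarizes them. The main arguments are collected in Section~\ref{sec_proofs}, and the auxiliary lemmas are proved in the Appendix.

\subsection{Basic Notation}
Logarithms are natural, and $c,C$ are positive constants that may change from line to line. They are absolute, except in connection with Theorem~\ref{th_power}. We write $x\vee y=\max\{x,y\}$ and $\poi(r;x)=e^{-x}x^r/r!$, with $0^0=1$. For a non-negative summable sequence $a=(a_i)_{i\ge1}$, its decreasing rearrangement is $a^\downarrow$, and $G_a(x)=\#\{i\ge1:a_i>x\}$. We use the standard facts
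\begin{equation}\label{eq_sort}
\|a^\downarrow-b^\downarrow\|_1=\int_0^\infty|G_a-G_b|\,dx\le\|a-b\|_1,
\qquad \|a^\downarrow-b^\downarrow\|_2\le\|a-b\|_2 .
\end{equation}
Norms, and sums with no stated range, run over indices $i\ge1$.

\section{Preliminaries}\label{sec_pre}
Let $X_1,\dots,X_n$ be i.i.d.\ with distribution $\mu$ on a countably infinite alphabet $\mathcal X$, and let $p=\mu^\downarrow$. Let $B_i$ be the number of occurrences of the symbol of rank $i$. The profile is $N=B^\downarrow$, and the naive estimator is $\bar p=N/n$.

As in \cite{osvz,agz}, the likelihood is defined on the larger set
\[
\Theta=\Big\{\theta_1\ge\theta_2\ge\dots\ge0:\ \sum_i\theta_i\le1\Big\},\qquad \theta_0=1-\sum_i\theta_i .
\]
The deficit $\theta_0$ is the mass of a continuous part, every draw from which is a new symbol. For a vector $x=(x_0,x_1,\dots)$ of non-negative integers with finite sum, let $\Phi(x)$ be the decreasing rearrangement of $x_1,x_2,\dots$ together with $x_0$ additional ones. Then $P_\theta(N)$ denotes the probability that $\Phi(x)=N$ when $x$ is multinomial with parameters $n$ and $(\theta_0,\theta_1,\dots)$.

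\subsection{The PML Estimator and the Minimax Risk}
\begin{definition}
A PML estimate for the profile $N$ is any $\hat p\in\Theta$ that maximizes $\theta\mapsto P_\theta(N)$.
\end{definition}

\begin{theorem}\cite{osvz}, \cite[Th.~1]{agz}
Every profile has at least one PML estimate.
\end{theorem}

All our results hold for every choice of maximizer.

\begin{definition}
For a family $\mathcal F$ of sorted probability distributions, let
\[
R_n(\mathcal F)=\inf_{\tilde p:\mathcal X^n\to\Theta}\ \sup_{\mu:\,\mu^\downarrow\in\mathcal F}\E\|\tilde p-\mu^\downarrow\|_1,
\qquad
\hat R_n(\mathcal F)=\sup_{p\in\mathcal F}\E\|\hat p-p\|_1 .
\]
\end{definition}

Let $\mathcal F_k$ be the family of sorted distributions with at most $k$ positive entries. For $n$ at least of order $k/\log k$, it is shown in \cite{hjw} that $R_n(\mathcal F_k)$ has the order
\begin{equation}\label{eq_hjw}
\sqrt{\frac{k}{n\log n}}+\min\Big\{\sqrt{\frac kn},\,n^{-1/3}\Big\},
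\end{equation}
where the second term is determined up to a factor $n^{o(1)}$. We quote this only for comparison.

\section{Root-$n$ Consistency}\label{sec_root}
Our first result compares the PML estimator with the naive one, sample by sample.

\begin{theorem}[Root-$n$ consistency]\label{th_root}
For every $n\ge1$ and every profile $N$ of size $n$,
\begin{equation}\label{eq_det}
\|\hat p-\bar p\|_2\le\frac1{\sqrt n},\qquad
\|\hat p-\bar p\|_1\le\frac{\sqrt5}{n}\sum_j\sqrt{N_j}.
\end{equation}
Consequently, for every sorted distribution $p$ and every $u>0$,
\begin{equation}\label{eq_risk}
\PP\Big(\|\hat p-p\|_2>\frac{2+\sqrt u}{\sqrt n}\Big)\le e^{-u},\qquad
\E\|\hat p-p\|_1\le5\sum_i\min\Big\{p_i,\sqrt{\frac{p_i}n}\Big\}.
\end{equation}
\end{theorem}

Section~\ref{pf_root} contains the proof.

The first inequality in (\ref{eq_det}) is an equality when $n\ge2$ and all observations are distinct, since then $\hat p_0=1$. By (\ref{eq_risk}), the rate is $n^{-1/2}$ in $\ell_2$, and hence in $\ell_\infty$, for every distribution. It is $n^{-1/2}$ in $\ell_1$ as soon as $\sum_i\sqrt{p_i}<\infty$.

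\subsection{The Posterior Counts Are Sub-Poissonian}
Call $\lambda=(\lambda_0,\lambda_1,\dots)$ an \emph{intensity} if its entries are non-negative and $|\lambda|=\sum_{i\ge0}\lambda_i$ is finite. Let $Q_\lambda(N)$ be the probability that $\Phi(Z)=N$, where $Z_0,Z_1,\dots$ are independent Poisson variables with means $\lambda_0,\lambda_1,\dots$. Put $\hat\lambda_i=n\hat p_i$ for $i\ge0$. We write $\PP_N$ and $\E_N$ for the law of $Z$ under $\hat\lambda$, conditioned on $\Phi(Z)=N$, and the corresponding expectation.

\begin{lemma}\label{lem_sub}
For every $i\ge0$ and $z\ge0$,
\begin{equation}\label{eq_sub}
\E_N\, z^{Z_i}\le e^{(z-1)\hat\lambda_i}.
\end{equation}
In particular $\E_NZ_i=\hat\lambda_i$, $\ \E_N(Z_i-\hat\lambda_i)^2\le\hat\lambda_i$, and $\PP_N(Z_i=0)\le e^{-\hat\lambda_i}$.
\end{lemma}

The lemma is proved in Section~\ref{pf_root}. The identity for the mean is the fixed-point equation of the EM algorithms in \cite{ossvz,agz}. Second-order conditions at the uniform distribution were studied in \cite{fk}, and (\ref{eq_sub}) is reminiscent of the gradient inequality for mixture likelihoods \cite{lindsay}. Theorem~\ref{th_root} rests on the variance bound, which makes the observed profile as close to $\hat\lambda$ as a typical sample from $\hat\lambda$ is guaranteed to be.

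The proof only rescales one coordinate at a time. Hence Theorem~\ref{th_root} also holds for the sieved estimator of \cite{agz} and for the maximizer over $\mathcal F_k$, whenever their likelihood is positive.

\subsection{Asymptotic Normality}
In the absence of ties, losing the labels has no first-order cost.

\begin{theorem}[Gaussian limit]\label{th_clt}
If the positive entries of $p$ are distinct, then $\sqrt n\,\|\hat p-B/n\|_2\to0$ in probability. Hence $\sqrt n(\hat p-p)$ converges in distribution in $\ell_2$ to the centered Gaussian vector with covariances $p_i\mathbf 1\{i=j\}-p_ip_j$.
\end{theorem}

See Section~\ref{pf_clt} for the proof.

\section{Logarithmic Gains over the Naive Estimator}\label{sec_gain}
When many symbols have similar probabilities, the PML estimator improves on (\ref{eq_risk}).

\begin{theorem}[Logarithmic gain]\label{th_gain}
Let $p$ be a sorted distribution and $\lambda_i=np_i$. For all real $L\ge1$, $\tau\ge1$ and $K\ge n^{1/3}\vee\sum_i\min\{1,\lambda_i\}$,
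\begin{equation}\label{eq_gain}
n\,\E\|\hat p-p\|_1\le C\bigg[\sum_i\min\Big\{\lambda_i,\sqrt{\frac{\lambda_i}L}\Big\}
+\sum_i\frac{\lambda_i}{\sqrt{\lambda_i+\tau}}
+e^{L}\sqrt\tau\,K\Big(\frac n{K^3}\Big)^{1/10}\bigg].
\end{equation}
\end{theorem}

This is proved in Section~\ref{pf_gain}. The three terms can be read as follows.
\begin{enumerate}
\item After division by $n$, the first term is the sum in (\ref{eq_risk}) with $nL$ observations in place of $n$.
\item The second term pays for the heavy symbols. Those with $\lambda_i\ge\tau$ are charged the empirical error $\sqrt{\lambda_i}$. Lemma~\ref{lem_sub} controls them, which is why the bound can go below $n^{-1/3}$.
\item The third term is the price of the gain. The number $K$ bounds the expected number of distinct observed symbols, while $n^{1/3}$ is the order of the description length of a suitably quantized profile. In the applications below, $L$ will be a small multiple of $\log(K^3/n)$.
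\end{enumerate}

\section{Minimax Optimality}\label{sec_minimax}
\subsection{Finite Alphabets of Unknown Size}
Define
\[
r(n,k)=\min\bigg\{1,\sqrt{\frac{k}{n\log(2+k^3/n)}}\bigg\}.
\]

\begin{theorem}[Optimality at every accuracy]\label{th_k}
For all $n\ge1$ and $k\ge2$,
\[
c\,r(n,k)\le R_n(\mathcal F_k)\le\hat R_n(\mathcal F_k)\le C\,r(n,k).
\]
The lower bound holds even if the $k$ possible symbols are known.
\end{theorem}

Section~\ref{pf_k} gives the proof.

For $k\le n^{1/3}$ the risk has order $\sqrt{k/n}$, and for $n^{1/3+\delta}\le k\le n\log n$ it has order $\sqrt{k/(n\log n)}$. In between, the factor left open in (\ref{eq_hjw}) is unbounded. At $k=n^{1/3}\log n$, for instance, the expression (\ref{eq_hjw}) has order $n^{-1/3}$, while the risk has order $n^{-1/3}\sqrt{\log n/\log\log n}$.

\subsection{Power-Law Envelope Families}
Envelope families are a standard model for sources on infinite alphabets \cite{bgg}. Let $\mathcal E_{\alpha,A}$ be the family of sorted distributions with $p_i\le Ai^{-\alpha}$ for all $i$.

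\begin{theorem}[Power laws]\label{th_power}
Let $1<\alpha<2$ and $A\ge1$. With constants depending only on $\alpha$ and $A$, for all large $n$,
\[
c\,(n\log n)^{-(1-1/\alpha)}\le R_n(\mathcal E_{\alpha,A})\le\hat R_n(\mathcal E_{\alpha,A})\le C\,(n\log n)^{-(1-1/\alpha)}.
\]
\end{theorem}

The argument is in Section~\ref{pf_power}.

For $\alpha>3/2$ this rate is polynomially below $n^{-1/3}$. The naive estimator does not attain it for any $\alpha\in(1,2)$. Indeed, the family contains a distribution with $\lfloor n^{1/\alpha}/2\rfloor$ symbols of mass $1/n$ and one further symbol. A constant fraction of the light symbols is unseen, which costs order $n^{-(1-1/\alpha)}$. For $\alpha>2$, Theorem~\ref{th_root} gives the parametric rate.

\section{Summary and Concluding Remarks}\label{sec_sum}
The thresholds $n^{-1/4}$ and $n^{-1/3}$ do not limit the PML estimator as an estimator of the sorted distribution. It is root-$n$ consistent on every alphabet and asymptotically normal in the absence of ties. Without tuning, it is minimax optimal up to constants on all finite alphabets and on the power-law families above. This is compatible with the lower bounds of \cite{han}, which concern the simultaneous optimal estimation of individual Lipschitz functionals. Our results are about exact maximizers, and we make no claim on the cost of computing them.

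\section{Proofs of the Main Results}\label{sec_proofs}

\subsection{Theorem \ref{th_root}}\label{pf_root}
\subsubsection{Proof of Lemma \ref{lem_sub}}
Conditioning on the sum of the Poisson variables gives
\begin{equation}\label{eq_poi}
Q_\lambda(N)=\poi(n;|\lambda|)\,P_\theta(N),\qquad \theta=(\lambda_i/|\lambda|)_{i\ge1}^\downarrow ,
\end{equation}
for $\lambda\ne0$, while $Q_0(N)=0$. The first factor is largest at $|\lambda|=n$. So $\hat\lambda$ maximizes $Q_\lambda(N)$ over all intensities, and the maximum is positive because $P_{\bar p}(N)>0$.

Let $\lambda'$ be obtained from $\hat\lambda$ by multiplying coordinate $i$ by $z$. This multiplies the probability of each vector $x$ by $z^{x_i}e^{-(z-1)\hat\lambda_i}$. Summing over the vectors with $\Phi(x)=N$,
\[
1\ge\frac{Q_{\lambda'}(N)}{Q_{\hat\lambda}(N)}=e^{-(z-1)\hat\lambda_i}\,\E_N\,z^{Z_i},
\]
which is (\ref{eq_sub}). Since $Z_i\le n$, the function $e^{(z-1)\hat\lambda_i}-\E_Nz^{Z_i}$ is smooth. It is non-negative and vanishes at $z=1$. Its first two derivatives there give $\E_NZ_i=\hat\lambda_i$ and $\E_NZ_i(Z_i-1)\le\hat\lambda_i^2$, hence the variance bound. The last claim is the case $z=0$.\done

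\subsubsection{Proof of Theorem \ref{th_root}}
Put $h_\tau(x)=x/\sqrt{x+\tau}$, with $h_0(x)=\sqrt x$. These functions are increasing and concave. The next lemma is proved in the Appendix.

\begin{lemma}\label{lem_mom}
Let $Y\ge0$ have mean $x$ and variance at most $x$. Then:
\begin{itemize}
\item[i)] $\E|Y-x|\le\min\{2x,\sqrt x\}\le\sqrt5\,h_1(x)$;
\item[ii)] $\E h_\tau(Y)\ge h_{\tau+1}(x)$ for $\tau\ge0$;
\item[iii)] $\E|Y\vee\tau-x\vee\tau|\le2h_\tau(x)$ for $\tau\ge1$.
\end{itemize}
\end{lemma}

It applies to $B_i$, and by Lemma~\ref{lem_sub} to $Z_i$ under $\PP_N$.

Take any $Z$ with $\Phi(Z)=N$. Put $Z_0$ ones in front of $(Z_i)_{i\ge1}$, and $Z_0$ zeros in front of $(\hat\lambda_i)_{i\ge1}$. The decreasing rearrangements of these two sequences are $N$ and $(\hat\lambda_i)_{i\ge1}$. By (\ref{eq_sort}), after taking $\E_N$,
\begin{equation}\label{eq_couple}
\|\hat\lambda-N\|_q^q\le\hat\lambda_0+\sum_i\E_N|Z_i-\hat\lambda_i|^q,\qquad q=1,2 .
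\end{equation}
For $q=2$ the right side is at most $|\hat\lambda|=n$. For $q=1$, parts i) and ii) of Lemma~\ref{lem_mom} bound it by
\[
\sqrt5\,\E_N\Big[Z_0+\sum_i\sqrt{Z_i}\Big]=\sqrt5\sum_j\sqrt{N_j}.
\]
This proves (\ref{eq_det}).

Next, $\|\bar p-p\|_q\le\|B/n-p\|_q$ by (\ref{eq_sort}). The variable $\|B/n-p\|_2$ has mean at most $n^{-1/2}$, and changing one observation changes it by at most $\sqrt2/n$. McDiarmid's inequality gives the first part of (\ref{eq_risk}). The second follows from $\E|B_i-np_i|\le\min\{2np_i,\sqrt{np_i}\}$, from $\E\sqrt{B_i}\le\min\{np_i,\sqrt{np_i}\}$, and from $2+\sqrt5<5$.\done

\subsection{Theorem \ref{th_clt}}\label{pf_clt}
Fix $J$ with $p_J>0$. Let $\delta=\min_{i\le J}(p_i-p_{i+1})>0$ and $\beta_J=\sum_{i>J}p_i$. We work on the event $\|B/n-p\|_\infty\le\delta/4$, whose probability tends to one. On it, for $i\le J$, we have $N_i=B_i$, and $N_i$ is at distance at least $\delta n/2$ from every other entry of $N$, including the zero entries.

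By (\ref{eq_det}), $|\hat\lambda_i-N_i|\le\sqrt n\le\delta n/4$ for large $n$. Under $\PP_N$, the variable $Z_i$ equals some entry of $N$. So $Z_i\ne N_i$ implies $|Z_i-\hat\lambda_i|\ge\delta n/4$. By (\ref{eq_sub}), $\E_Ne^{t(Z_i-\hat\lambda_i)}\le e^{nt^2}$ for $|t|\le1$. Taking $t=\pm\delta/8$ gives
\[
\E_N(Z_i-\hat\lambda_i)^2\le\E_N(Z_i-N_i)^2\le2n^2e^{-\delta^2n/64},\qquad i\le J .
\]
Use this in (\ref{eq_couple}) for $i\le J$, and the variance bound for $i>J$. We obtain
\[
\frac1n\|\hat\lambda-N\|_2^2\le2Jne^{-\delta^2n/64}+1-\sum_{i\le J}\hat p_i ,
\]
and the right side tends to $\beta_J$ in probability by Theorem~\ref{th_root}.

On the same event, $(N_i)_{i>J}$ is the decreasing rearrangement of $(B_i)_{i>J}$. By (\ref{eq_sort}) and the triangle inequality, $\|N-B\|_2^2\le4\sum_{i>J}(B_i-np_i)^2$, and this bound has mean at most $4n\beta_J$. As $\beta_J$ can be made arbitrarily small, $\|\hat\lambda-B\|_2/\sqrt n\to0$ in probability. The central limit theorem for bounded i.i.d.\ vectors in a Hilbert space completes the proof.\done

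\subsection{Theorem \ref{th_gain}}\label{pf_gain}
We first show that $\hat\lambda$ and the true intensity nearly agree on a class of smooth statistics. We then approximate Lipschitz functions by the means of such statistics.

\subsubsection{Preliminaries}
Let $\mathcal G$ be the set of functions $g$ on the non-negative integers with $g(0)=0$ and $|g(r)-g(r')|\le|\sqrt r-\sqrt{r'}|$. Let $\Pt g(x)=\sum_{r\ge0}\poi(r;x)g(r)$. For $g\in\mathcal G$ we have $|\Pt g(x)|\le x$, and $\Pt g(x)/x\to g(1)$ as $x\to0$. For intensities $\lambda,\lambda'$ define
\[
\langle g,\lambda\rangle=\lambda_0g(1)+\sum_i\Pt g(\lambda_i),\qquad
d(\lambda,\lambda')=\sup_{g\in\mathcal G}|\langle g,\lambda\rangle-\langle g,\lambda'\rangle|,\qquad
M(\lambda)=\lambda_0+\sum_i\min\{1,\lambda_i\}.
\]

Fix $t\in(0,1]$. Partition the non-negative integers into the cell $\{0\}$ and the cells $[a_l,a_{l+1})$, $l\ge1$, where
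\[
a_1=1,\qquad a_{l+1}=a_l+\lceil t^2\sqrt{a_l}\,\rceil .
\]
Note that $\{1\}$ is a cell. Quantization on the square-root scale and the resulting exponent $1/3$ go back to \cite{ado}, and quantized multiplicities are used in \cite{css}.

Describe a profile $N$ in two stages. The first gives the number $A_l$ of its entries in the $l$th cell, for each $l\ge1$. The second locates these entries within their cells. Let $\pi(N)$ be the probability of obtaining $N$ by drawing $A_l$ independent uniform points from the $l$th cell, for each $l$.

The following single-letter estimate is proved in the Appendix.

\begin{lemma}\label{lem_letter}
Let $g\in\mathcal G$, $x\ge0$ and $q(r)=\poi(r;x)e^{t(g(r)-\Pt g(x))}$. Let $\bar q(r)$ be the maximum of $q$ on the cell of $r$. Then $\sum_{r\ge0}\bar q(r)\le1+Ct^2\min\{1,x\}$.
\end{lemma}

\subsubsection{Agreement on Smooth Statistics}
\begin{lemma}\label{lem_match}
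Let $\lambda=np$, with $\lambda_0=0$, and let $K$ be as in Theorem~\ref{th_gain}. Then $\E\,d(\hat\lambda,\lambda)\le CK(n/K^3)^{1/10}$.
\end{lemma}

\emph{Proof:} Let $\lambda'$ be any intensity, let $g\in\mathcal G$, and put $\Delta=\sum_jg(N_j)-\langle g,\lambda'\rangle$. We claim that
\begin{equation}\label{eq_lik}
Q_{\lambda'}(N)\,e^{t\Delta}\le\pi(N)\,e^{Ct^2M(\lambda')}.
\end{equation}
For $i\ge1$, let $q_i$ and $\bar q_i$ be as in Lemma~\ref{lem_letter} with $x=\lambda'_i$. Let $q_0(r)=\poi(r;\lambda'_0)e^{tg(1)(r-\lambda'_0)}$. Since $|tg(1)|\le1$, the sum of $q_0$ is at most $e^{t^2\lambda'_0}$. The left side of (\ref{eq_lik}) equals
\[
\sum_{x:\,\Phi(x)=N}\ \prod_{i\ge0}q_i(x_i)\le\sum_{x:\,\Phi(x)=N}q_0(x_0)\prod_{i\ge1}\bar q_i(x_i).
\]
Group all finitely supported vectors $x$ according to $x_0$ and the cells of $x_1,x_2,\dots$. The last product is constant on each group. A group is a product of cells, and $\{0\}$ and $\{1\}$ are cells. So in any group that meets $\{\Phi=N\}$, exactly a fraction $\pi(N)$ of the vectors satisfy $\Phi(x)=N$. The sum is therefore at most
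\[
\pi(N)\sum_{r\ge0}q_0(r)\prod_{i\ge1}\sum_{r\ge0}\bar q_i(r),
\]
and Lemma~\ref{lem_letter} gives (\ref{eq_lik}).

We now count the first-stage descriptions. Since $a_{l+1}\le2a_l$, we have $\sqrt{a_{l+1}}-\sqrt{a_l}\ge t^2/3$, so $a_l\ge t^4l^2/9$. Every profile of size $n$ satisfies $\sum_la_lA_l\le n$. For any $\beta>0$, the number $S$ of sequences $(A_l)$ with this property obeys
\[
\log S\le\beta n-\sum_{l\ge1}\log(1-e^{-\beta a_l})
\le\beta n-\int_0^\infty\log\big(1-e^{-\beta t^4y^2/9}\big)\,dy
=\beta n+\frac{C}{t^2\sqrt\beta}.
\]
With $\beta=(t^2n)^{-2/3}$ this is at most $Cn^{1/3}t^{-4/3}$. The sum of $\pi(N)$ over the profiles of size $n$ is at most $S$. Jensen's inequality then gives
\begin{equation}\label{eq_count}
\E\log\frac{\pi(N)}{P_p(N)}\le\log S\le Cn^{1/3}t^{-4/3}.
\end{equation}

By (\ref{eq_poi}) and $\poi(n;n)\ge1/(e\sqrt n)$, both $\lambda'=\lambda$ and $\lambda'=\hat\lambda$ satisfy $Q_{\lambda'}(N)\ge P_p(N)/(e\sqrt n)$. Apply (\ref{eq_lik}) to one of them with $g$ and to the other with $-g$, and multiply. The terms $\sum_jg(N_j)$ cancel, and the supremum over $g$ yields
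\[
t\,d(\hat\lambda,\lambda)\le2\log\frac{e\sqrt n\,\pi(N)}{P_p(N)}+Ct^2\big(M(\hat\lambda)+M(\lambda)\big).
\]
By Lemma~\ref{lem_sub}, $\PP_N(Z_i\ge1)\ge\frac12\min\{1,\hat\lambda_i\}$ and $\E_NZ_0=\hat\lambda_0$. So $M(\hat\lambda)$ is at most twice the number of positive entries of $N$. That number has mean at most $M(\lambda)\le K$. With (\ref{eq_count}), we get
\[
\E\,d(\hat\lambda,\lambda)\le C\big(n^{1/3}t^{-7/3}+tK\big).
\]
The choice $t=(n/K^3)^{1/10}\le1$ makes the two terms equal.\done

\subsubsection{Approximation by Poisson Means}
Put $\omega(x)=\min\{x,\sqrt{x/L},\sqrt{\tau/L}\}$.

\begin{lemma}\label{lem_approx}
There is $b\le Ce^L\sqrt\tau$ such that the following hold.
\begin{itemize}
\item[i)] If $\psi$ is $1$-Lipschitz on $[0,\infty)$, constant on $[\tau,\infty)$, and $\psi(0)=0$, then some $g\in b\,\mathcal G$ satisfies $|\Pt g-\psi|\le C\omega$ and $|g(1)|\le C$.
\item[ii)] Some $g_*\in b\,\mathcal G$ satisfies $c\,\omega\le\Pt g_*\le C\omega$ and $g_*(1)\ge c$.
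\end{itemize}
\end{lemma}

Approximations of type i), with $L$ of order $\log n$, are central to \cite{hs}. We need all $L\ge1$, and we give a direct proof in the Appendix.

\subsubsection{Proof of Theorem \ref{th_gain}}
We split the integral $n\|\hat p-p\|_1=\int_0^\infty|G_{\hat\lambda}-G_\lambda|$ at $\tau$.

For the lower range, let $\psi(x)=\int_0^{\min\{x,\tau\}}\operatorname{sign}(G_{\hat\lambda}-G_\lambda)$. Lemma~\ref{lem_approx}~i) gives
\[
\int_0^\tau|G_{\hat\lambda}-G_\lambda|=\sum_i\psi(\hat\lambda_i)-\sum_i\psi(\lambda_i)
\le b\,d(\hat\lambda,\lambda)+C\Big[\hat\lambda_0+\sum_i\omega(\hat\lambda_i)\Big]+C\sum_i\omega(\lambda_i).
\]
Part ii) controls the bracket:
\[
c\Big[\hat\lambda_0+\sum_i\omega(\hat\lambda_i)\Big]\le\langle g_*,\hat\lambda\rangle
\le\langle g_*,\lambda\rangle+b\,d(\hat\lambda,\lambda)\le C\sum_i\omega(\lambda_i)+b\,d(\hat\lambda,\lambda).
\]
By Lemma~\ref{lem_match}, the expectation of the lower range is bounded by the first and third terms of (\ref{eq_gain}).

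For the upper range, let $\Phi(Z)=N$. For $x\ge\tau\ge1$ we have $G_N(x)=\#\{i\ge1:Z_i>x\}$. Using Lemma~\ref{lem_mom} and $h_\tau\le\sqrt2\,h_{\tau+1}$,
\[
\int_\tau^\infty|G_{\hat\lambda}-G_N|\le\sum_i\E_N|Z_i\vee\tau-\hat\lambda_i\vee\tau|
\le2\sum_ih_\tau(\hat\lambda_i)\le2\sqrt2\,\E_N\sum_ih_\tau(Z_i)\le2\sqrt2\sum_jh_\tau(N_j).
\]
The last sum equals $\sum_ih_\tau(B_i)$. By concavity, its mean is at most $\sum_ih_\tau(\lambda_i)$. Likewise
\[
\E\int_\tau^\infty|G_N-G_\lambda|\le\sum_i\E|B_i\vee\tau-\lambda_i\vee\tau|\le2\sum_ih_\tau(\lambda_i).
\]
These two bounds give the second term of (\ref{eq_gain}).\done

\subsection{Theorem \ref{th_k}}\label{pf_k}
\subsubsection{Achievability}
If $k^3\le n$, then (\ref{eq_risk}) gives $\hat R_n(\mathcal F_k)\le5\sqrt{k/n}\le Cr(n,k)$. If $k>n^2$, then $r(n,k)\ge c$, and the loss never exceeds $2$. In the remaining case, apply Theorem~\ref{th_gain} with
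\[
K=\min\{k,n\},\qquad L=1+\tfrac1{20}\log(K^3/n),\qquad \tau=Ln/K .
\]
The first term is at most $\sqrt{nk/L}$ by the Cauchy--Schwarz inequality. The second is at most $n/\sqrt\tau=\sqrt{nK/L}$. The third equals $e^{2-L}\sqrt{nKL}\le C\sqrt{nK/L}$. Since $k\le n^2$, we have $L\ge c\log(2+k^3/n)$. Together with the trivial bound $2$, this proves the upper bound.

\subsubsection{Preliminaries for the Converse}
We use moment-matching priors, as in \cite{wy,hjw}, on many intervals at once, and combine them by Assouad's method. The next two lemmas are proved in the Appendix. The second is standard.

\begin{lemma}\label{lem_prior}
For integers $1\le s\le D$, there are laws $\nu_+,\nu_-$ on $[0,1]$ with equal moments up to order $D$ and mean at most $C/s^2$, whose distribution functions satisfy $\int_0^1|F_+-F_-|\ge c/(Ds)$.
\end{lemma}

\begin{lemma}\label{lem_tv}
Let two laws on $[a,b]$, $0\le a<b$, have equal moments up to order $D$. The squared total variation distance between the corresponding Poisson mixtures is at most $\sum_{j>D}((b-a)^2/b)^j/j!$.
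\end{lemma}

\subsubsection{Converse in a Poisson Model}
Let $\ell\ge1$ and $D=\lceil40\ell\rceil$. Take positive integers $s\le D$, $W\le V$ and $m$ with
\begin{equation}\label{eq_m}
C_0\ell^4\le m\le e^\ell ,
\end{equation}
where $C_0$ is a large absolute constant. For $V-W<w\le V$, let $I_w=[\ell(w-1)^2,\ell w^2]$. Independently for each $w$, draw a uniform sign $\sigma_w$, and then $m$ i.i.d.\ points from the increasing affine image of $\nu_{\sigma_w}$ on $I_w$. These $mW$ points and one further point equal to $2n$ are the coordinates of a random intensity $\lambda$, with $\lambda_0=0$. We observe independent Poisson counts with these means. We claim that every non-negative sorted estimate $\tilde\lambda$ satisfies
\begin{equation}\label{eq_bayes}
\E\|\tilde\lambda-\lambda^\downarrow\|_1\ge c\,mWV/s .
\end{equation}

On the interior of $I_w$, $G_\lambda(x)$ is a deterministic function plus the number of points of the $w$th group that exceed $x$. Let $G_{w,\pm}$ be its conditional mean given $\sigma_w=\pm$. By Lemma~\ref{lem_prior},
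\[
\delta_w:=\int_{I_w}|G_{w,+}-G_{w,-}|\ge\frac{c\,m|I_w|}{Ds}.
\]
Since $Ds\le(41\ell)^2$, a large enough $C_0$ ensures
\[
\E\int_{I_w}|G_\lambda-G_{w,\sigma_w}|\le\sqrt m\,|I_w|\le\delta_w/8 .
\]

On $I_w$ the ratio $(b-a)^2/b$ in Lemma~\ref{lem_tv} is at most $4\ell$, and $\sum_{j>D}(4e\ell/j)^j\le e^{-D}$. Hence the laws of the observations given $\sigma_w=+$ and $\sigma_w=-$ are within total variation distance $me^{-D/2}\le1/2$. Le Cam's two-point inequality gives
\[
\E\int_{I_w}|G_{\tilde\lambda}-G_{w,\sigma_w}|\ge\delta_w/4 .
\]
Thus $\E\int_{I_w}|G_{\tilde\lambda}-G_\lambda|\ge\delta_w/8$. Summing over $w$, and using $\sum_w|I_w|\ge\ell VW$ and (\ref{eq_sort}), proves (\ref{eq_bayes}).

\subsubsection{Converse for a Fixed Sample Size}
Let $\tilde p$ have worst-case risk $R$ over the distributions on $k$ given symbols. Comparing $(\frac34,\frac14)$ with $(\frac34+\frac1{8\sqrt n},\frac14-\frac1{8\sqrt n})$ by the two-point inequality shows that
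\begin{equation}\label{eq_two}
R\ge c/\sqrt n .
\end{equation}

Suppose $mW+1\le k$, and let $n^*$ be the total count in the Poisson model. If $n^*<n$, put $\tilde\lambda=0$. Otherwise, order the $n^*$ observations at random and apply $\tilde p$ to the first $n$. Given $\lambda$ and $n^*$, these are i.i.d.\ with law $\lambda/|\lambda|$. Put $\tilde\lambda=n^*\tilde p$. Since $|\lambda|\ge2n$, Chebyshev's inequality gives $\PP(n^*<n\mid\lambda)\le4/|\lambda|$. Hence
\[
\E\big[\|\tilde\lambda-\lambda^\downarrow\|_1\,\big|\,\lambda\big]\le|\lambda|R+\sqrt{|\lambda|}+4 .
\]
Combining this with (\ref{eq_bayes}) and (\ref{eq_two}), we find that
\begin{equation}\label{eq_red}
R\ge c\,\frac{mWV}{sn}\qquad\text{whenever }\E|\lambda|\le Cn .
\end{equation}

It remains to choose the parameters. Fix $\ell_0\ge2$ such that $\lfloor e^y\rfloor\ge C_0y^4\vee4y$ for all $y\ge\ell_0$. Let
\[
\ell=\ell(k)=\ell_0+\log(2+k^3/n),\qquad v=\sqrt{n/(k\ell)} .
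\]
Assume first that $k\le n\ell$, that is, $v\ge1/\ell$. We show that $R\ge c\sqrt{k/(n\ell)}$. For bounded $k$ this is (\ref{eq_two}). As $\ell\le\ell_0+\log(2+k^3)$, we may therefore assume $k-1\ge C_0\ell^4$. Take
\[
m=\min\{k-1,\lfloor e^\ell\rfloor\},\qquad W=\lfloor(k-1)/m\rfloor,\qquad V=\lceil v\rceil,\qquad s=\lceil1/v\rceil .
\]
Then (\ref{eq_m}) holds, $s\le D$, $k/4\le mW\le k-1$, and $V/s\ge v/2$.

We check that $W\le V$. If $m=k-1$, then $W=1$. Otherwise $W\le2ke^{-\ell}\le v$, because $e^{2\ell}\ge4\ell\cdot k^3/n$.

We also check the total mass. If $v\ge1$, the random points sum to at most $k\ell V^2\le4n$. If $v<1$, the only interval is $[0,\ell]$, and their expected sum is at most $Ck\ell/s^2\le Cn$. So (\ref{eq_red}) applies and gives $R\ge c\,kv/n=c\sqrt{k/(n\ell)}\ge c\,r(n,k)$.

If instead $k>n\ell(k)$, let $k'$ be the largest integer below $k$ with $k'\le n\ell(k')$. Then $k'\ge2$ and $k'+1>n\ell(k'+1)\ge n\ell(k')$. The bound just proved for $k'$ symbols gives $R\ge c$.\done

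\subsection{Theorem \ref{th_power}}\label{pf_power}
\subsubsection{Achievability}
Let $\lambda_i\le Ani^{-\alpha}$. Comparison with integrals gives, for every $y>0$,
\[
\sum_i\min\{\lambda_i,\sqrt{y\lambda_i}\}\le Cy(n/y)^{1/\alpha},\qquad\sum_i\min\{1,\lambda_i\}\le Cn^{1/\alpha}.
\]
Apply Theorem~\ref{th_gain} with $K=Cn^{1/\alpha}\ge\sqrt n$, $\tau=n^{1/50}$ and $L=1+\frac1{50}\log n$. Taking $y=1/L$, the first term is at most $Cn^{1/\alpha}L^{1/\alpha-1}$. Taking $y=\tau$, the second is at most $Cn^{1/\alpha}\tau^{1/2-1/\alpha}$. The third is at most $Cn^{1/\alpha-1/50}$. Since $\alpha<2$, the first bound dominates.

\subsubsection{Converse}
Let $k=\lceil(n\log n)^{1/\alpha}\rceil$, $\beta=k^{1-\alpha}/4$ and $n'=\lceil2n\beta\rceil$. Given a distribution $q$ on $k$ known symbols, let $\mu$ equal $\beta q$ on them and give mass $1-\beta$ to one further symbol. For $i\le k$,
\[
\mu^\downarrow_{i+1}\le\beta/i\le i^{-\alpha}/4\le(i+1)^{-\alpha},
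\]
so $\mu^\downarrow\in\mathcal E_{\alpha,A}$. From $n'$ observations of $q$ we can simulate $n$ observations of $\mu$. By Chebyshev's inequality, we run out of observations with probability at most $1/(n\beta)$.

Let $\tilde p$ have worst-case risk $R$ on $\mathcal E_{\alpha,A}$. Estimate $q^\downarrow$ by a point of $\mathcal F_k$ nearest in $\ell_1$ to $(\tilde p_2,\tilde p_3,\dots)/\beta$. Its risk is at most $2R/\beta+2/(n\beta)$. Now $n\beta$ has order $k/\log n$, so it tends to infinity and $r(n',k)\ge c$. Theorem~\ref{th_k} gives $R\ge c\beta$ for large $n$.\done

\appendices
\section{Supporting Results}

\subsection{Proof of Lemma \ref{lem_mom}}
We may assume $x>0$. The first inequality in i) is immediate, and the second is checked separately for $x\le1/4$ and $x\ge1/4$.

For ii), let $Y'$ have the size-biased law of $Y$. Then $\E Y'=\E Y^2/x\le x+1$. By convexity,
\[
\E h_\tau(Y)=x\,\E(Y'+\tau)^{-1/2}\ge x(x+1+\tau)^{-1/2}.
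\]

For iii), if $x\ge\tau/2$, the left side is at most $\sqrt x\le\sqrt3\,h_\tau(x)$. If $x<\tau/2$, it equals
\[
\E(Y-\tau)_+\le\frac{\E(Y-x)^2}{4(\tau-x)}\le\frac{x}{2\tau}\le h_\tau(x).
\]
\done

\subsection{Proof of Lemma \ref{lem_letter}}
The case $x=0$ is trivial. Let $Y$ be Poisson with mean $x>0$, and put $f=g-\Pt g(x)$. Since $\E f(Y)=0$,
\begin{equation}\label{eq_l1}
\sum_{r\ge0}q(r)\le1+t^2\,\E\big[f(Y)^2e^{|f(Y)|}\big].
\end{equation}
On the $l$th cell, $\bar q-q$ is at most the total variation of $q$ over the cell. It is non-zero at no more than $t^2\sqrt{a_l}$ points. Also $\poi(r-1;x)=\poi(r;x)\,r/x$ and $|f(r)-f(r-1)|\le r^{-1/2}$. Therefore
\begin{equation}\label{eq_l2}
\sum_{r\ge0}(\bar q-q)(r)\le t^2\sum_{r\ge2}\sqrt r\,|q(r)-q(r-1)|
\le e\,t^2\,\E\Big[e^{|f(Y)|}\Big(\frac{\sqrt Y\,|Y-x|}{x}+1\Big)\mathbf 1\{Y\ge2\}\Big].
\end{equation}

If $x\le1$, then $|f(0)|\le x$, $|f(r)|\le\sqrt r+1$ and $\poi(r;x)\le x^r/r!$. So the expectations in (\ref{eq_l1}) and (\ref{eq_l2}) are at most $Cx$.

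If $x\ge1$, put $U=|Y-x|/\sqrt x$. Then $|\sqrt Y-\sqrt x|\le U$ and $\E U\le1$. Hence $|f(Y)|\le U+1$ and $\sqrt Y\,|Y-x|/x\le U(1+U)$. The Poisson moment generating function gives $\E e^{2U}\le2e^{e^2}$, so both expectations are at most $C$.\done

\subsection{Proof of Lemma \ref{lem_approx}}
We reduce the problem to Gaussian deconvolution in the plane, using the classical representation of a non-central chi-square law as a Poisson mixture of gamma laws. Let $\gamma(z)=\pi^{-1}e^{-|z|^2}$ on $\mathbb R^2$. Its Fourier transform is $e^{-|\xi|^2/4}$. We claim that for every radial $b$-Lipschitz function $H$ on $\mathbb R^2$, there is $g\in b\,\mathcal G$ with
\begin{equation}\label{eq_plane}
\Pt g(|z|^2)=(H*\gamma)(z)-(H*\gamma)(0).
\end{equation}

Write $H(z)=h(|z|)$. Let $\Gamma_r$ be the sum of the first $r+1$ terms of a sequence of independent standard exponential variables, and put $g_0(r)=\E h(\sqrt{\Gamma_r})$. For $x=|z|^2$, polar coordinates give
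\[
(H*\gamma)(z)=\int_0^\infty h(\sqrt y)\,e^{-x-y}\sum_{r\ge0}\frac{(xy)^r}{(r!)^2}\,dy=\Pt g_0(x).
\]
Since $\E\sqrt{\Gamma_r}=(1+\frac1{2r})\E\sqrt{\Gamma_{r-1}}$ and $\E\sqrt{\Gamma_{r-1}}\le\sqrt r$,
\[
|g_0(r)-g_0(r-1)|\le b\,\E\big(\sqrt{\Gamma_r}-\sqrt{\Gamma_{r-1}}\big)\le\frac b{2\sqrt r}\le b\big(\sqrt r-\sqrt{r-1}\big).
\]
So $g=g_0-g_0(0)$ satisfies the claim. Below, $T=\sqrt L$, so that $\omega(u^2)=T^{-1}\min\{Tu^2,u,\sqrt\tau\}$.

\emph{Part i).} Fix a real radial Schwartz function $\kappa$ of integral one whose Fourier transform $\widehat\kappa$ is supported in the unit disc. Let $\kappa_T(z)=T^2\kappa(Tz)$. Define the usual deconvolution kernel $\eta$ by $\widehat\eta(\xi)=\widehat\kappa(\xi/T)e^{|\xi|^2/4}$, so that $\eta*\gamma=\kappa_T$. The derivatives of $\widehat\eta$ of order at most two are bounded by $CT^2e^{T^2/4}$, and vanish for $|\xi|>T$. By the Cauchy--Schwarz inequality and Plancherel's theorem,
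\[
\|\eta\|_{L^1}\le C\|(1+|z|^2)\eta\|_{L^2}\le CT^3e^{T^2/4}\le Ce^L .
\]

The function $F(z)=\psi(|z|^2)$ is bounded and $2\sqrt\tau$-Lipschitz. So $H=F*\eta$ is radial and $Ce^L\sqrt\tau$-Lipschitz. By (\ref{eq_plane}), there is $g\in b\,\mathcal G$ with $\Pt g(|z|^2)=F_T(z)-F_T(0)$, where $F_T=F*\kappa_T$. From $|F(z-w)-F(z)|\le\min\{2|z||w|+|w|^2,\,2\sqrt\tau|w|\}$ we get
\[
|F_T(z)-F(z)|\le C\min\{|z|/T+T^{-2},\ \sqrt\tau/T\},\qquad|F_T(0)|\le CT^{-2}.
\]
This proves the required bound for $|z|\ge1/T$. For $|z|\le1/T$, the inequality $|F(w)|\le|w|^2$ gives
\[
|\nabla^2F_T(z)|\le\int|z-w|^2\,T^4\,|(\nabla^2\kappa)(Tw)|\,dw\le C .
\]
By symmetry $\nabla F_T(0)=0$. Hence $|F_T(z)-F_T(0)-F(z)|\le C|z|^2=C\omega(|z|^2)$ in this range too. Dividing by $|z|^2$ and letting $z\to0$ gives $|g(1)|\le C$.

\emph{Part ii).} Let $J_0$ be the Bessel function, so that $J_0(y|z|)$ is the average of $\cos(\xi\cdot z)$ over the circle $|\xi|=y$. This function of $z$ is $y$-Lipschitz, and convolution with $\gamma$ multiplies it by $e^{-y^2/4}$. Put $a=1/(2\sqrt\tau)\le T/2$ and
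\[
H(z)=-\frac1T\int_a^Te^{y^2/4}J_0(y|z|)\,\frac{dy}{y^2}.
\]
The Lipschitz constant of $H$ is at most $T^{-1}e^{L/4}\log(T/a)\le2e^L\sqrt\tau$. By (\ref{eq_plane}), some $g_*\in b\,\mathcal G$ satisfies
\[
\Pt g_*(u^2)=\frac1T\int_a^T\big(1-J_0(yu)\big)\,\frac{dy}{y^2}.
\]
The function $1-J_0(y)$ lies between two positive multiples of $\min\{1,y^2\}$. So it suffices to estimate $I=\int_a^T\min\{u^2,y^{-2}\}\,dy$. Clearly $I\le\min\{Tu^2,2u,2\sqrt\tau\}$. Let $y_0$ be the point of $[a,T/2]$ nearest to $1/u$. Integrating only over $[y_0,2y_0]$ gives $I\ge\frac18\min\{Tu^2,u,\sqrt\tau\}$. Thus $c\,\omega\le\Pt g_*\le C\omega$, and letting $u\to0$ gives $g_*(1)\ge c$.\done

\subsection{Proof of Lemma \ref{lem_prior}}
On $[0,\pi]$ define
\[
f(\phi)=\frac{\sin(s\phi/2)}{s\sin(\phi/2)},\qquad u(\phi)=\frac sD\,f(\phi)^4\sin(4D\phi).
\]
The function $f^4$ is a cosine polynomial of degree $2(s-1)$. So $u'$ is a cosine polynomial whose frequencies all exceed $2D$, and
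\begin{equation}\label{eq_orth}
\int_0^\pi u'(\phi)\sin^{2j}(\phi/2)\,d\phi=0,\qquad0\le j\le D .
\end{equation}
We have $|f|\le C/(1+s\phi)$ and $|f'|\le Cs/(1+s\phi)$. As $s\le D$, it follows that $|u'|\le Cs(1+s\phi)^{-4}$. Hence $\int_0^\pi|u'|\le C_1$ for an absolute constant $C_1$, and $\int_0^\pi\phi^2|u'|\le C/s^2$.

Take the positive and negative parts of $u'(\phi)\,d\phi/C_1$, and map them to $[0,1]$ by $\phi\mapsto\sin^2(\phi/2)$. By (\ref{eq_orth}) they have equal mass. Adding the same atom at $0$ to both gives probability laws $\nu_+$ and $\nu_-$. Their moments agree up to order $D$ by (\ref{eq_orth}), and their mean is at most $C/s^2$.

At the point $\sin^2(\phi/2)$, the difference $F_+-F_-$ equals $u(\phi)/C_1$. Since $f\ge c$ on $[0,1/s]$ and $4D/s\ge4$,
\[
\int_0^1|F_+-F_-|=\frac1{2C_1}\int_0^\pi|u(\phi)|\sin\phi\,d\phi
\ge\frac{c\,s}D\int_0^{1/s}\phi\,|\sin(4D\phi)|\,d\phi\ge\frac c{Ds}.
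\]
\done

\subsection{Proof of Lemma \ref{lem_tv}}
Let $\nu$ be the difference of the two laws, and put $f(r)=\int\poi(r;x)\,\nu(dx)$. We have
\[
\sum_{r\ge0}\frac{\poi(r;x)\poi(r;y)}{\poi(r;b)}=e^{(x-b)(y-b)/b}.
\]
By the Cauchy--Schwarz inequality and the power series of the exponential,
\[
\Big(\sum_{r\ge0}|f(r)|\Big)^2\le\sum_{r\ge0}\frac{f(r)^2}{\poi(r;b)}
=\sum_{j\ge0}\frac1{j!\,b^j}\Big(\int(x-b)^j\,\nu(dx)\Big)^2
\le4\sum_{j>D}\frac{(b-a)^{2j}}{j!\,b^j}.
\]
The total variation distance is $\frac12\sum_{r\ge0}|f(r)|$.\done

\end{document}
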